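\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathcal F}}
\def\e{\varepsilon}
\def\la{\lessapprox}
\def\p#1{{\left({#1}\right)}}
\def\n#1{{\left\|{#1}\right\|}}
\def\tn#1{{|\!|\!|{#1}|\!|\!|}}
\def\jp#1{{\langle{#1}\rangle}}
\def\dv{\operatorname{div}}
\def\curl{\operatorname{curl}}

\title[Quadratic Schr\"odinger equations in the plane]
{Quadratic derivative Schr\"odinger equations in the plane,
with and without null structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Global existence for small localised data is proved for quadratic
quasilinear Schr\"odinger systems in two space dimensions. No null
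condition is needed if every nonlinear term carries two derivatives.
In particular, all smooth nonlinearities $f(\nabla u)$ of quadratic order
are covered. For general nonlinear terms, we give a null condition which is
necessary and sufficient for the nonlinear part of small solutions to obey
the linear decay estimate.
\end{abstract}
\maketitle

\section{Introduction}
Consider the Cauchy problem
\begin{equation}\label{eq}
\left\{
\begin{aligned}
(i\partial_t+\Delta)u&=F(u,\nabla u,\nabla^2u),\\
u(0,x)&=\varphi(x),\qquad t\in\R,\ x\in\R^n,
\end{aligned}
\right.
\end{equation}
for a $\C^d$-valued function $u$. The function $F(z,p,q)$ is smooth near the
origin in the real sense, so that it may involve complex conjugates, and
$F(0)=0$, $F'(0)=0$. The datum is small in
\[
\Sigma^s=\{\varphi:\ x^\beta\partial^\alpha\varphi\in L^2
\text{ for }|\alpha|+|\beta|\le s\}.
\]

Ruzhansky and Sugimoto \cite{RS} discussed the question of global existence
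for $F=f(\nabla u)$. For $n\ge3$ and nonlinear terms of degree at least four,
they showed that an angular null structure reduces the smoothness required of
$\varphi$. If smoothness is not an issue, quadratic terms $f(\nabla u)$ need
no structure when $n\geq3$ (Hayashi, Miao and Naumkin \cite{HMN}; see
\cite{KP} for high dimensions). For $n=2$ free solutions decay only like
$1/t$, which is not integrable, and one has to ask whether a structure is
needed for existence itself. We show the following for $n=2$:
\begin{itemize}
\item Global existence needs no null structure if each nonlinear term carries
two derivatives, even for quasilinear systems (Section \ref{S4}).
\item For general $F$, one algebraic condition on the quadratic terms gives
global existence, linear decay and scattering (Section \ref{S5}).
\item This condition is necessary for the decay estimate (Section \ref{S6}).
\end{itemize}

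To state the results, we write the differential of $F$ in the symmetric
variable $q=(q_{jl})$ as $G^{jl}\dot q_{jl}$, where $G^{jl}=G^{lj}$ and
repeated indices are summed. We always assume that
\begin{equation}\label{sym}
\text{the real linear maps $G^{jl}(z,p,q)$ are symmetric on $\C^d=\R^{2d}$.}
\end{equation}
This is no restriction for semilinear equations. For $d=1$ it says that
$\partial F/\partial q_{jl}$ is real, as in the local theory of Kenig, Ponce
and Vega \cite{KPV} (see also \cite{MMT}). Below, $s$ is a large absolute
integer, solutions are taken in
$L^\infty_{loc}(\Sigma^s)\cap C(\Sigma^{s-1})$, and
$\jp{x}=(1+|x|^2)^{1/2}$.

Our first result concerns nonlinear terms of the form
\begin{equation}\label{two}
F(z,p,q)=h^{jl}(z)q_{jl}+O(|p|^2+|q|^2),\qquad
\text{$h^{jl}(z)$ Hermitian matrices.}
\end{equation}
\begin{thm}\label{A}
Let $n=2$ and $0<\theta\le1/4$. Suppose that $F$ satisfies \eqref{sym} and
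\eqref{two}. If $\e=\n{\varphi}_{\Sigma^s}$ is small enough, then \eqref{eq}
has a unique global solution. With $\nu=(\jp t+|x|^2)^{1/2}/\jp t$, it
satisfies
\[
|\nabla^ju(t,x)|\le C\e\jp t^{-1}\min(\nu,1)^{j-1-\theta}\jp\nu^{-3}
\qquad(j=0,1,2).
\]
\end{thm}
Theorem \ref{A} applies, for example, to every equation
\[
i\partial_tu+g^{jl}(u,\nabla u)\partial_j\partial_lu=f(u,\nabla u),
\qquad f=O(|\nabla u|^2),
\]
with a real metric $g$ such that $g(0,0)=I$. The solution has a
non-oscillating part of size $1/t$ for $|x|\sim t$, which acts on the
oscillating part as a long range perturbation. In this respect Theorem
\ref{A} is a Schr\"odinger counterpart of Lindblad's theorem \cite{Li} on
quasilinear wave equations without the null condition.

Next we drop \eqref{two}. Let $Q$ be the quadratic Taylor polynomial of $F$,
and set $Q[u]=Q(u,\nabla u,\nabla^2u)$. Our null condition reads
\begin{equation}\label{null}
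\text{$Q[ae^{ix\cdot\xi}]$ has mean value zero in $x$ for all
$a\in\C^d$, $\xi\in\R^2$.}
\end{equation}
It holds for the divergence of any quadratic expression, and for all terms
$\partial^\alpha u\,\partial^\beta u$ and
$\partial^\alpha\bar u\,\partial^\beta\bar u$ with $\alpha+\beta\ne0$. It
fails for $u^2$, $\bar u\partial_1u$ and $|\nabla u|^2$.
\begin{thm}\label{B}
Let $n=2$ and suppose that $F$ satisfies \eqref{sym}. Then \eqref{null} holds
if and only if, for all $\varphi$ with $\e=\n\varphi_{\Sigma^s}$ small enough,
\eqref{eq} has a global solution with
\begin{equation}\label{lin}
\n{u(t)-e^{it\Delta}\varphi}_{L^\infty}\le C\e^2\jp t^{-1}.
\end{equation}
In this case the solution is unique, and $e^{-it\Delta}u(t)$ converges in
$L^2$ as $t\to\pm\infty$.
\end{thm}
The two proofs combine to give the following, which contains the case of an
arbitrary $f(\nabla u)$.
\begin{cor}\label{Cor}
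Let $n=2$ and suppose that $F=f(\nabla u,\nabla^2u)$ satisfies \eqref{sym}. If
$\e=\n\varphi_{\Sigma^s}$ is small enough, then the solution is global,
$\n{\nabla u(t)}_{L^\infty}\le C\e\jp t^{-1}$, and $e^{-it\Delta}\nabla u(t)$
converges in $L^2$ as $t\to\pm\infty$.
\end{cor}

The closest earlier results in the plane are as follows.
\begin{itemize}
\item Scalar semilinear equations without products of $u$ and $\bar u$ were
treated by Cohn \cite{Co}, by Hayashi and Naumkin \cite{HN1} for analytic
data, by Delort \cite{De} for $Q_1(u,\nabla u)+Q_2(\bar u,\nabla\bar u)$, and
by Germain, Masmoudi and Shatah \cite{GMS} for nonlocal terms. Further
semilinear results are in \cite{BHN} and \cite{HN2}.
\item Products of $u$ and $\bar u$ have a much larger space-time resonant set
\cite{GMS}. Zheng \cite{Zh} treated such a term with an additional derivative
structure, and Wang \cite{Wa} handled such interactions for finite depth
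capillary water waves.
\item Ikeda, Katayama and Sunagawa \cite{IKS} found a different null
condition, for semilinear systems with resonant masses.
\item Ifrim and Tataru \cite{IT2} obtained global solutions of quasilinear
equations with cubic nonlinear terms.
\end{itemize}
See also Liu \cite{Liu} for almost global existence with $u^2$ and $\bar u^2$,
and for a recent account of the literature. Some scalar semilinear cases of
Theorem \ref{B} and Corollary \ref{Cor} overlap with these works. To our
knowledge, Theorem \ref{A} and the characterisation in Theorem \ref{B} are
new. Unlike \cite{RS}, we do not try to lower $s$, and $F$ does not depend on
$x$. We leave global existence undecided when both \eqref{two} and
\eqref{null} fail.

The article is organised as follows. In Section \ref{S2} we use the smoothing
effect to solve linear equations whose coefficients may be larger than $1/t$
for $|x|\ll t$. This frees the proof of Theorem \ref{A} from any sharp
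analysis of low frequencies. Section \ref{S3} contains energy estimates for
the generators of rotations and dilations. These two fields control the curl
and the divergence of $(x+2it\nabla)u$, an idea which goes back to \cite{GH}
and \cite{HMN}. Note that the symbol $x-2t\xi$ vanishes on the classical
orbits which define the structure condition of \cite{RS}. The decay estimates
are proved in Sections \ref{S4} and \ref{S5}, and the necessity of
\eqref{null} in Section \ref{S6}.

\section{A smoothing estimate and local solutions}\label{S2}
This section provides the linear estimate which recovers the loss of
derivatives. From now on $n=2$, $P=i\partial_t+\Delta$, $\n\cdot_p$ is the
$L^p(\R^2)$-norm, and $(f,g)=\operatorname{Re}\int f\cdot\bar g\,dx$. For
$T\ge1$ we set
\[
\nu_T=T^{-1}(T+|x|^2)^{1/2},\quad w_0=T^{-1/2}\jp{\nu_T}^{-3/2},\quad
w=(\jp{\nu_T}/\nu_T)^{1/4}w_0 .
\]
Let $R=\chi(\varsigma D)$, where $0\le\varsigma\le1$ and
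$\chi\in C_0^\infty$ is a fixed real even function with $\chi(0)=1$.
\begin{prop}\label{smooth}
There is an absolute integer $k_0$ with the following property. Let
$I=[t_0,t_1]$ have length at most $T$. Let $G^{jl}=G^{lj}$ and $B^j$ be real
linear maps depending on $(t,x)$, with $G^{jl}$ symmetric and
\begin{equation}\label{coef}
|G|\le\eta\jp{\nu_T}^{-3},\qquad
|[G,i]|+|\partial_tG|+|\partial_x^\alpha\nabla G|+|\partial_x^\alpha B|
\le\eta ww_0
\end{equation}
for $|\alpha|\le k_0$. Suppose that $\Phi\in C(I;H^3)\cap C^1(I;H^1)$ solves
\[
P\Phi=R\partial_j(G^{jl}\partial_lR\Phi)+RB^j\partial_jR\Phi+f .
\]
If $\eta$ is small, then we have
\[
\sup_I\n\Phi_{H^1}\le(1+C\eta)\n{\Phi(t_0)}_{H^1}+C\n f_{L^1(I;H^1)} .
\]
The smallness of $\eta$ and the constant $C$ do not depend on $T$ or
$\varsigma$.
\end{prop}
\begin{proof}
We use a positive commutator, as in \cite{Do} and \cite{KPV}. Weights on the
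scale $|x|\sim t$ were used in \cite{BHN} and \cite{IKS}.

Let $\Psi^k(\mu)$ be the class of operators whose symbols satisfy
$|\partial_x^\alpha\partial_\xi^\beta\sigma|\le
C\mu(x)\jp\xi^{k-|\beta|}$. Our weights $\mu$ are products of powers of $T$,
$\nu_T$ and $\jp{\nu_T}$. They are temperate uniformly in $T$, so the calculus
of \cite[Sections 18.5--18.6]{Ho} gives
\[
|(Af,g)|\le C\n{\mu_1f}_{H^r}\n{\mu_2g}_{H^{k-r}}\qquad
(A\in\Psi^k(\mu_1\mu_2)).
\]
Only finitely many seminorms are involved, and this fixes $k_0$. We set
$\mathcal G^{jl}=RG^{jl}R$, $\mathcal B^j=RB^jR$, $Y=\sup_I\n\Phi_{H^1}$ and
\[
\ell(t)=\n{w\nabla\Phi}_{H^{1/2}}+T^{-1/2}\n\Phi_{H^1}.
\]
Note that $\n{w_0\Phi}_{H^{3/2}}\le C\ell$.

Let $X=mx$ with $m=T^{-1}(\nu_T\jp{\nu_T})^{-1/2}$. The symmetric matrix
$\nabla X$ has the eigenvalues $m$ and
$m+x\cdot\nabla m\ge m\jp{\nu_T}^{-2}/2=w^2/2$. We also have
\[
|X|\le1,\qquad|\nabla X|\le Cw^2\jp{\nu_T}^2,\qquad
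|\partial^\alpha X|\le C_\alpha T^{-1}\quad(|\alpha|\ge2).
\]
The operator
$\mathcal M=\jp D^{1/2}(X\cdot\nabla+\frac12\dv X)\jp D^{1/2}\in\Psi^2(1)$ is
scalar, real and skew-adjoint. Hence
\[
-\frac d{dt}(i\mathcal M\Phi,\Phi)
=-2(\mathcal M\Phi,\Delta\Phi)+2(\mathcal M\Phi,P\Phi).
\]
With $g=\jp D^{1/2}\Phi$, the first term on the right equals
\[
2((\partial_jX_l)\partial_jg,\partial_lg)-\tfrac12((\Delta\dv X)g,g)
\ge c\ell^2-CT^{-1}Y^2 .
\]
By the symmetry of $G$, we have
\[
(\mathcal M\Phi,\partial_j\mathcal G^{jl}\partial_l\Phi)
=-\tfrac12([\mathcal G^{jl},\mathcal M]\partial_j\Phi,\partial_l\Phi)
-(\mathcal G^{jl}[\partial_j,\mathcal M]\Phi,\partial_l\Phi).
\]
Since $\mathcal M$ is scalar, each term in the symbol of
$[\mathcal G,\mathcal M]$, including the integral remainder, contains an
$x$-derivative of $G$ or of $X$. Thus
$[\mathcal G,\mathcal M]\in\eta\Psi^1(w^2)$. Moreover
\[
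\mathcal G[\partial_j,\mathcal M]\in\eta\Psi^1(w^2)\nabla+\eta\Psi^1(w_0^2),
\qquad\mathcal M\mathcal B^j\in\eta\Psi^2(ww_0).
\]
It follows that $|(\mathcal M\Phi,P\Phi)|\le C\eta\ell^2+CY\n f_{H^1}$. For
small $\eta$ we obtain
\begin{equation}\label{mor}
\int_I\ell^2dt\le CY^2+CY\n f_{L^1H^1}.
\end{equation}

Now let $A=-\Delta+\partial_j\mathcal G^{jl}\partial_l$ and
$E=((1+A)\Phi,\Phi)$, so that $E=(1+O(\eta))\n\Phi_{H^1}^2$. We have
\[
E'=(A_t\Phi,\Phi)-2((1+A)\Phi,iA\Phi+i\mathcal B^j\partial_j\Phi+if).
\]
Here $(A\Phi,iA\Phi)=0$,
$2(\Phi,iA\Phi)=([\mathcal G^{jl},i]\partial_j\Phi,\partial_l\Phi)$, and
$(1+A)i\mathcal B^j\in\eta\Psi^2(ww_0)$. Hence
$|E'|\le C\eta\ell^2+CY\n f_{H^1}$. By \eqref{mor},
\[
Y^2\le(1+C\eta)\n{\Phi(t_0)}_{H^1}^2+C\eta Y^2+CY\n f_{L^1H^1},
\]
which gives the result.
\end{proof}

Let $[\varphi]_T$ be the least $\eta$ such that
$|\partial^\alpha\varphi|\le\eta ww_0$ for $|\alpha|\le k_0+4$. When $F$
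satisfies \eqref{two}, we weaken the requirement for $\alpha=0$ to
$|\varphi|\le\eta\jp{\nu_T}^{-3}$. Write $U=(u,\nabla u,\nabla^2u)$. If $u$ is
a solution and $[u]_T$ is small, then \eqref{coef} holds with $\eta=C[u]_T$
for $G=G(U)$, and for $B=\partial_pF(U)$ or $B=\nabla(G(U))$. In the case
\eqref{two}, this is because $F$, $\partial_pF$ and $[G,i]$ are $O(|p|+|q|)$.
\begin{prop}\label{local}
Let $s\ge s_0=k_0+11$. There is $\eta_1>0$ such that, if $\varphi\in\Sigma^s$
and $[\varphi]_T\le\eta_1$ for some $T\ge1$, then \eqref{eq} has a unique
solution on an interval $[0,\tau]$, and
$\n{u(t)}_{\Sigma^s}\le C_T\n\varphi_{\Sigma^s}$ there. For given $F$ and $s$,
the time $\tau>0$ depends only on $T$ and on an upper bound for
$\n\varphi_{\Sigma^{s_0}}$.
\end{prop}
\begin{proof}
For $\varsigma>0$, the problem $Pu=RF(RU)$, $u(0)=R\varphi$, is locally
solvable in $\Sigma^s\cap H^\infty$ by iteration. The operators $R$ are
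uniformly bounded for $[\,\cdot\,]_T$ and on weighted $L^2$ spaces. Let
$k=s_0$ or $s$, and let $\Phi=(\partial^\alpha u)_{|\alpha|<k}$. As long as
$[u]_T$ is small, $\Phi$ solves a system as in Proposition \ref{smooth}, in
which $f$ collects the terms with at most $k-1$ derivatives on each factor.
The Gagliardo--Nirenberg inequalities give $\n f_{H^1}\le C\n u_{H^k}$. Since
$|RU|\le C_T\jp x^{-3}$, we also have
\[
\frac d{dt}\|\jp x^ku\|_2\le C\|\jp x^{k-1}\nabla u\|_2+C\|\jp x^kF(RU)\|_2
\le C_T\n u_{\Sigma^k}.
\]
As $\Sigma^k=H^k\cap\jp x^{-k}L^2$, Gronwall's inequality yields
$\n u_{\Sigma^k}\le C_T\n\varphi_{\Sigma^k}$ for $t\le1$. The case $k=s_0$
bounds $[\partial_tu]_T\le C_T\n{\partial_tu}_{\Sigma^{s_0-2}}$, so $[u]_T$
stays small up to a time $\tau$ of the stated kind. The embedding
$\Sigma^s\subset\Sigma^{s-1}$ is compact, and we obtain a solution by letting
$\varsigma\to0$ along a sequence. Uniqueness follows from Proposition
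\ref{smooth} with $R=I$, applied on short intervals to the difference of two
solutions, with coefficients averaged over the segment between them.
\end{proof}

\section{Energy estimates with vector fields}\label{S3}
In this section we show that pointwise decay keeps the growth of high order
energies slow. Our assumptions are preserved by $u(t)\mapsto\bar u(-t)$, so we
only go forward in time. Until the end of Section \ref{S5} \emph{the datum is
placed at $t=1$}. We set $\nu=\nu_t(x)$, $\nu_*=\min(\nu,1)\ge t^{-1/2}$, and
\begin{gather*}
S=2t\partial_t+x\cdot\nabla,\qquad\Omega=x_1\partial_2-x_2\partial_1,\\
\psi=|x|^2/4t,\qquad J=x+2it\nabla=2it\,e^{i\psi}\nabla e^{-i\psi}.
\end{gather*}
A direct computation gives
\begin{gather}
\Delta g=\frac i{2t}\,x\cdot\nabla g-\frac i{2t}Sg+Pg,\label{ell}\\
\dv Jg=(S+2)g+2itPg,\qquad\curl Jg=-\Omega g.\label{dc}
\end{gather}
We write $Z^\alpha=\partial_x^{\alpha'}S^{\alpha_3}\Omega^{\alpha_4}$, and we
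call $k(\alpha)=\alpha_3+\alpha_4$ its \emph{rank} and
$|\alpha|=|\alpha'|+2k(\alpha)$ its \emph{order}. Reordering the factors
produces terms of lower rank with the same number of $\partial_x$'s.

We fix an even integer $N$ such that $M=N-99\ge N/2+k_0+10$, and we take
$s=N+4$. Then $Z^\alpha u\in C(\Sigma^3)\cap C^1(\Sigma^1)$ for
$|\alpha|\le N$. Let $\delta>0$ be small, let $\e=\n\varphi_{\Sigma^s}$ be
small depending on $\delta$, and put $\e_1=\e^{3/4}$. The notation
\[
A\la B\quad\text{or}\quad A=\tilde O(B)
\]
means $|A|\le C_\delta t^{C\delta}B$, where the constant in the exponent does
not depend on $\delta$. Other constants may depend on $\delta$. With
\[
\omega_j=\nu_*^{\min(j,2)-1-\theta}\jp\nu^{-3},
\]
we consider two a priori assumptions on an interval $[1,T_*)$:
\begin{alignat}{2}
|Z^\alpha u|&\le\e_1t^{-1+k(\alpha)\delta}\omega_{|\alpha'|}
&\qquad&(|\alpha|\le M),\label{bsA}\\
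|Z^\alpha u|&\le\e_1t^{-1}\jp\nu^{-3}&&(|\alpha|\le M).\label{bsB}
\end{alignat}
\begin{prop}\label{energy}
Let $u$ be a solution. Suppose either that \eqref{bsB} holds, or that
\eqref{two} and \eqref{bsA} hold. Then we have
\begin{equation}\label{E}
\|\jp\nu^jZ^\alpha u\|_2+t\|\jp\nu^jPZ^\alpha u\|_2\la\e
\qquad(j+|\alpha|\le N-2).
\end{equation}
\end{prop}
We turn to its proof. The fields $\partial_x$ and $\Omega$ commute with $P$,
and $PS=(S+2)P$. For $|\alpha|\le N$, the chain rule therefore gives
\begin{equation}\label{chain}
PZ^\alpha u=\sum c(U)[Z^{\beta_1}u,\dots,Z^{\beta_m}u,Z^\gamma u]
=\sum b\,Z^\gamma u,
\end{equation}
where $m\ge1$, $c(U)$ is real multilinear and smooth in $U$, and
\[
|\beta_i|\le N/2+2,\qquad\sum k(\beta_i)+k(\gamma)\le k(\alpha),\qquad
|\gamma'|\le|\alpha'|+2 .
\]
The difference
\begin{equation}\label{rest}
PZ^\alpha u-\partial_j(G^{jl}(U)\partial_lZ^\alpha u)
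\end{equation}
has the same form with $|\gamma|\le N+1$. We apply Proposition \ref{smooth}
with $R=I$ and $\eta=C\e_1$ on the intervals $[T,2T]\cap[1,T_*)$,
$T=1,2,4,\dots$.

Assume \eqref{bsB} and let $\Phi=(Z^\alpha u)_{|\alpha|\le N}$. The terms of
\eqref{rest} with $\gamma'\ne0$ have the form $B^j\partial_j\Phi$. The others
are bounded in $H^1$ by $C\e_1T^{-1}\n\Phi_{H^1}$. Hence $\n\Phi_{H^1}$ grows
at most by a factor $1+C\e_1$ on each interval, and $\n\Phi_{H^1}\la\e$.
Together with \eqref{chain}, this gives \eqref{E} for $j=0$.

In the second case the undifferentiated factors are too large for this
argument. We compensate with the following inequality.
\begin{lem}\label{well}
We have
\[
\sum_{j=0}^2\|\omega_{2-j}\nabla^jg\|_2\le
C\p{\n g_{H^1}+t^{-3/8}\n{Sg}_2+t^{5/8}\n{Pg}_2}.
\]
\end{lem}
\begin{proof}
Let $\omega=\nu\omega_0\ge\omega_1$. Since $|\nabla\nu|\le1/t\le\nu^2$, we
have $|\nabla\omega_0|\le C\omega$ and $|\nabla\omega^2|\le C$. Also
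$\omega^2\le\omega_0\le t^{5/8}$ and $\omega_2\le1$. Integration by parts
gives
\begin{align*}
\|\omega_0\nabla^2g\|_2&\le C\n{\omega_0\Delta g}_2+C\n{\omega\nabla g}_2,\\
\n{\omega\nabla g}_2^2&\le\n g_2\n{\omega_0\Delta g}_2+C\n g_{H^1}^2 .
\end{align*}
By \eqref{ell},
$\n{\omega_0\Delta g}_2\le\n{\omega\nabla g}_2+t^{-3/8}\n{Sg}_2
+t^{5/8}\n{Pg}_2$. The three inequalities imply the claim.
\end{proof}

Assume \eqref{two} and \eqref{bsA}. We can write
\begin{equation}\label{two'}
F=h^{jl}(u)\partial_j\partial_lu+c(U)[U',U'],\qquad U'=(\nabla u,\nabla^2u).
\end{equation}
So each term of \eqref{chain} or \eqref{rest} has
$\sum|\beta_i'|+|\gamma'|\ge2$. Since $t^{-1}\omega_0\le1$ and
$t^{-1}\omega_1^2\le\omega_2$, we obtain
\begin{equation}\label{b}
|\partial_x^\beta b|\le C\e_1t^{-1+(k(\alpha)-k(\gamma))\delta}\omega_{2-j},
\qquad j=\min(|\gamma'|,2),
\end{equation}
for $|\beta|\le k_0+1$. Here $Z^\gamma u$ is a component of
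$\nabla^jZ^{\tilde\gamma}u$ with $k(\tilde\gamma)=k(\gamma)$ and
$|\tilde\gamma'|\le|\alpha'|$. We argue by induction on the rank, in the
spirit of \cite{Li}. For $0\le k\le N/2$ we set
\[
\Phi_k=(Z^\alpha u)_{|\alpha|\le N,\,k(\alpha)=k},\qquad
D_k=\sum_{\substack{|\beta|\le N-1\\k(\beta)<k}}\
\sum_{j=0}^2\|\omega_{2-j}\nabla^jZ^\beta u\|_2 .
\]
For the indices $\beta$ in this sum, \eqref{b} gives
\begin{equation}\label{PD}
\|PZ^\beta u\|_2\le C\e_1t^{-1+k\delta}D_k .
\end{equation}
We apply Lemma \ref{well} to these $Z^\beta u$ and absorb its last term by
\eqref{PD}. The result is
\begin{equation}\label{Dk}
D_k\le C\sum_{l<k}\n{\Phi_l}_{H^1}+Ct^{-3/8}\n{\Phi_k}_{H^1}.
\end{equation}

Now let $k(\alpha)=k$. There are three kinds of terms in \eqref{rest}.
\begin{itemize}
\item If $k(\gamma)<k$, then $|\tilde\gamma|\le N-2$, and the term is bounded
in $H^1$ by $C\e_1T^{-1+k\delta}D_k$.
\item If $k(\gamma)=k$ and $\gamma'=0$, it is bounded in $H^1$ by
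$C\e_1T^{-1}\n{\Phi_k}_{H^1}$.
\item If $k(\gamma)=k$ and $\gamma'\ne0$, then some factor of $b$ is
differentiated. Indeed, by \eqref{two'} the only exception is
$h^{jl}(u)\partial_j\partial_lZ^\alpha u$, which has been subtracted. The
factors of $b$ have rank zero, and $t^{-1}\omega_1\le Cww_0$. So the term has
the form $B^j\partial_j\Phi_k$ with \eqref{coef}.
\end{itemize}
By Proposition \ref{smooth} and \eqref{Dk}, we have on each interval
\[
\sup\n{\Phi_k}_{H^1}\le(1+C\e_1)\n{\Phi_k(T)}_{H^1}
+CT^{k\delta}\sum_{l<k}\sup\n{\Phi_l}_{H^1}.
\]
Induction on $k$ gives $\n{\Phi_k}_{H^1}\la\e$. Then \eqref{PD} and
\eqref{Dk} give \eqref{E} for $j=0$.

It remains to insert the weights. In both cases we have
\[
|PZ^\alpha u|\la t^{-1}\jp\nu^{-3}\sum_{|\gamma|\le|\alpha|+2}|Z^\gamma u|
\qquad(\nu\ge1).
\]
So the bound for the second term in \eqref{E} follows from the bounds already
known for smaller $j$. For the first term we integrate
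\[
\frac d{dt}\||x|^jZ^\alpha u\|_2\le2j\||x|^{j-1}\nabla Z^\alpha u\|_2
+\||x|^jPZ^\alpha u\|_2\la\e t^{j-1}.
\]
Proposition \ref{energy} follows by induction on $j$.

\medskip
Under either set of assumptions we have $[u(t)]_t\le C\e_1$, and \eqref{E}
bounds $\n{u(t)}_{\Sigma^{s_0}}$ on bounded intervals. By Proposition
\ref{local} and continuity, \emph{global existence follows once we prove
\eqref{bsA}, respectively \eqref{bsB}, with $C\e$ in place of $\e_1$}, where
$C$ does not depend on $T_*$.

For this we need a form of the Brezis--Gallouet inequality \cite{BG}. Let
$J^{(m)}=mx+2it\nabla$ and $\hat g=\F g=\int e^{-ix\cdot\xi}g\,dx$.
\begin{lem}\label{sob}
For $t\ge1$ and $m=\pm1,\pm2,\pm3$, we have
\begin{align*}
\n g_\infty&\la\n{\nabla g}_2+t^{-10}\n g_{H^2},\\
t\n g_\infty+\n{\hat g}_\infty&\la\|J^{(m)}g\|_2+t^{-8}\n g_{\Sigma^2}.
\end{align*}
\end{lem}
\begin{proof}
For the first inequality, split $\int|\hat g|\,d\xi$ at $|\xi|=t^{\pm10}$ and
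use the Schwarz inequality. For the second, apply the first to $e^{-im\psi}g$
and to $e^{it|\xi|^2/m}\hat g$.
\end{proof}

\section{Equations without null structure}\label{S4}
In this section we prove Theorem \ref{A}. We assume \eqref{two} and
\eqref{bsA}, and we improve \eqref{bsA}. The first step is a decay estimate
with a small loss.
\begin{lem}\label{rough}
For $j+|\alpha|\le N-10$, we have
\begin{equation}\label{R}
|Z^\alpha u|\la\e t^{-1}\nu_*^{\min(|\alpha'|,2)-1}\jp\nu^{-j}.
\end{equation}
\end{lem}
\begin{proof}
Let $g=Z^\beta u$ and $V=\jp\nu^jJg$, where $j+|\beta|\le N-5$. By \eqref{E}
we have $\n V_{H^2}\la\e t$. By \eqref{dc}, \eqref{E} and $|\nabla\nu|\le1/t$,
the divergence and the curl of $V$ are $\tilde O(\e)$ in $H^1$. Hence
$\n{\nabla V}_{H^1}\la\e$, and also $\|J(\jp\nu^j\nabla g)\|_2\la\e$. Lemma
\ref{sob} gives
\[
\jp\nu^j(|Jg|+t|\nabla g|)\la\e .
\]
We have $xg=Jg-2it\nabla g$ and
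$\n g_\infty^2\le C\n g_2\n{\nabla g}_\infty\la\e^2/t$. These bounds prove
\eqref{R}, except when $|\alpha'|\ge2$ and $\nu\le1$.

For that case let $|\beta|\le N-10$. By what we have proved and \eqref{two'},
the right hand sides in \eqref{dc} and their gradients are
$\tilde O(\e t^{-1/2})$ in $L^\infty$. They are also $\tilde O(\e)$ in $L^2$.
Interpolation and the Calder\'on--Zygmund inequality with $p=1/\delta$ give
\[
\n{\nabla Jg}_\infty\le C\n{\nabla Jg}_{W^{1,p}}\la\e t^{-1/2}.
\]
Hence $t|\nabla^2g|\le C(|\nabla Jg|+|g|+|x||\nabla g|)\la\e\nu$.
\end{proof}

Let $t^{C_1\delta}$ be the loss in \eqref{R}, and set
\[
\kappa=C_1\delta/\theta,\qquad
\mathcal R=\{t^{-\kappa}\le|x|/t\le t^\kappa\},\qquad
\mathcal R'=\{t^{-\kappa}/2\le|x|/t\le2t^\kappa\}.
\]
Outside the interior of $\mathcal R$ we have
$t^{C_1\delta}\le C\nu_*^{-\theta}\jp\nu$, and therefore
\begin{equation}\label{out}
|Z^\alpha u|\le C\e t^{-1}\omega_{|\alpha'|}\jp\nu^{-j}
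\qquad(j+|\alpha|\le N-14).
\end{equation}
So only $\mathcal R$ has to be considered. Let $y=x/2t$ and $r=|x|$. In
$\mathcal R'$ we have $\nu\sim|y|$, powers of $|y|$ are $\tilde O(1)$, and
\begin{equation}\label{absorb}
t^{-1/5}\le C\min(|y|,|y|^{-1})^N
\end{equation}
if $\delta$ is small. We use \eqref{absorb} to absorb error terms into the
weights.

For $g=Z^\alpha u$, we separate the oscillating part by writing
\[
g=g^0+t^{-1}e^{i\psi}A_g,\qquad A_g=\frac{2t^2}{ir}e^{-i\psi}\partial_rg .
\]
\begin{lem}\label{split}
Let $\beta\ne0$ and $|\alpha|+|\beta|\le N-20$. In $\mathcal R'$ we have
\begin{gather}
|A_g|+t|g^0|\la\e,\qquad|\nabla A_g|+t|\nabla g^0|\la\e t^{-1},\label{slow}\\
\partial_x^\beta g=t^{-1}e^{i\psi}(iy)^\beta A_g+\tilde O(\e t^{-2}).
\label{symb}
\end{gather}
\end{lem}
\begin{proof}
The first bound in \eqref{slow} follows from \eqref{R}. So does the second for
the angular derivative $r^{-1}\Omega$. For the radial derivative we have
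\[
t^{-1}e^{i\psi}\partial_rA_g=-\partial_rg^0
=\frac{2t}{ir}\Big(\partial_r^2g-\frac{ir}{2t}\partial_rg
-\frac1r\partial_rg\Big).
\]
By \eqref{ell}, the last bracket equals
$Pg-\frac i{2t}Sg-\frac2r\partial_rg-r^{-2}\Omega^2g=\tilde O(\e t^{-2})$.
This proves \eqref{slow}, and hence \eqref{symb} for $|\beta|=1$.
Differentiating $\partial_rg=i|y|t^{-1}e^{i\psi}A_g$, we find
$A_{\partial_jg}=iy_jA_g+\tilde O(\e/t)$. Now \eqref{symb} follows by
induction.
\end{proof}

From here on, $g=S^{\alpha_3}\Omega^{\alpha_4}u$ has rank $k\le M/2$, and
$j=M-2k$. Since $M$ is odd, $j\ge1$. We claim that in $\mathcal R$
\begin{equation}\label{goal}
|A_g|\le C\e t^{k\delta}\omega_0\jp y^{-j},\qquad
|g^0|\le C\e t^{-1+k\delta}\omega_0 .
\end{equation}
By \eqref{symb}, this gives \eqref{bsA} with $C\e$ in place of $\e_1$.

We first estimate $Pg$. We use \eqref{bsA} and \eqref{symb}, with $|\beta|=1$
for $|y|\le1$ and $|\beta|=j$ for $|y|\ge1$. They give
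$|A_g|\le C\e_1t^{k\delta}\omega_0\jp y^{-j}$ in $\mathcal R'$. Hence, by
\eqref{symb} again,
\[
|\partial_x^\beta g|\le C\e_1t^{-1+k\delta}|y|^{|\beta|}\omega_0\jp y^{-j}
\qquad(|\beta|=1,2).
\]
Up to $\tilde O(\e^3t^{-3})$, the function $Pg$ is bounded by products
$|\partial^{\beta_1}g_1||\partial^{\beta_2}g_2|$. Here $g_1,g_2$ are of the
same kind as $g$, their ranks add up to at most $k$, $|\beta_i|\le2$, and
$|\beta_1|+|\beta_2|\ge2$. As $\e_1^2\le\e$, we obtain in $\mathcal R'$
\begin{equation}\label{source}
|Pg|\le C\e t^{-2+k\delta}\nu_*^{-2\theta}\jp y^{-3-j}.
\end{equation}

We follow $A_g$ along a ray by testing with a wave packet, a method due to
Ifrim and Tataru \cite{IT1}. Fix $y_0\ne0$. The ray $x=2ty_0$ enters
$\mathcal R$ at a time $t_0\ge1$ and then stays in it. For
$\chi\in C_0^\infty(\{|\zeta|<1/2\})$, let
$\chi_t(x)=t^{-3/2}\chi(t^{-3/4}(x-2ty_0))$. This function is supported in
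$\mathcal R'$ for $t\ge t_0$. Put $\tilde g=te^{-i\psi}g$. By \eqref{slow} and
one integration by parts in the term $te^{-i\psi}g^0$, we have
\begin{equation}\label{test}
\int\tilde g\chi_t\,dx=A_g(t,2ty_0)\int\chi\,d\zeta+\tilde O(\e t^{-1/4}).
\end{equation}
Fix $\chi$ with $\int\chi=1$ and denote the left hand side by
$\mathcal A(t)$. We have
\begin{gather*}
i(\partial_t+t^{-1}x\cdot\nabla)\tilde g+\Delta\tilde g=te^{-i\psi}Pg,\\
\partial_t\chi_t+t^{-1}\dv(x\chi_t)=(4t)^{-1}(\dv(\zeta\chi))_t .
\end{gather*}
Since $\dv(\zeta\chi)$ has integral zero and
$\n{\Delta\chi_t}_1\le Ct^{-3/2}$, \eqref{test} gives
\begin{equation}\label{ode}
i\mathcal A'(t)=\int te^{-i\psi}Pg\,\chi_t\,dx+\tilde O(\e t^{-5/4}).
\end{equation}
By \eqref{out}, the first bound in \eqref{goal} holds at $t=t_0$. The errors
in \eqref{test} and \eqref{ode} contribute at most $C\e t_0^{-1/5}$, which is
acceptable by \eqref{absorb}. If $k\ge1$, we insert \eqref{source} in
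\eqref{ode} and integrate $t^{-1+k\delta}$. This gives the first bound in
\eqref{goal}.

If $k=0$, this would lose a logarithm, so we look at the resonant term. By
Lemma \ref{split},
\[
U=(u^0,0,0)+t^{-1}e^{i\psi}(A_u,\,iy\otimes A_u,\,-y\otimes y\otimes A_u)
+\tilde O(\e t^{-2}).
\]
Hence $Pu=\sum_{|m|\le2}e^{im\psi}c_m+\tilde O(\e^2t^{-3})$, where
$|c_m|+t|\nabla c_m|\la\e^2t^{-2}$. After an integration by parts, the terms
with $m\ne1$ contribute $\tilde O(\e^2t^{-7/4})$ to \eqref{ode}. By
\eqref{two'}, we have
\[
tc_1=\mathcal HA_u,\qquad\mathcal H=-y_jy_l\,h_1^{jl}(u^0),
\]
where $h_1$ is the linear part of $h$. Thus
\[
i\mathcal A'(t)=\mathcal H(t,2ty_0)\mathcal A(t)+\tilde O(\e t^{-5/4}).
\]
The matrix $\mathcal H$ need not be integrable in time, but it is Hermitian.
So $\frac d{dt}|\mathcal A|=\tilde O(\e t^{-5/4})$, and the first bound in
\eqref{goal} holds for $k=0$ as well.

Finally we follow $g^0$ with $x$ fixed. Let $(t,x_0)\in\mathcal R$ and
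$t_1=|x_0|^{1/(1+\kappa)}$. The segment $[t_1,t]\times\{x_0\}$ lies in
$\mathcal R$ and starts on its boundary. For $t_1\le\tau\le t$ and
$\rho=|x_0|^{3/4}$, we have, as in \eqref{test},
\[
\mathcal B(\tau):=\rho^{-2}\int g(\tau,x)\chi\Big(\frac{x-x_0}\rho\Big)dx
=g^0(\tau,x_0)+\tilde O(\e\tau^{-5/4}).
\]
We use $i\partial_tg=Pg-\Delta g$ and move $\Delta$ onto $\chi$, where it
contributes $\tilde O(\e\tau^{-5/2})$. By \eqref{source},
\[
|\mathcal B'(\tau)|\le C\e\tau^{-2+k\delta}\min(\sigma,1)^{-2\theta}
\jp\sigma^{-4},\qquad\sigma=|x_0|/\tau .
\]
By \eqref{out}, $|\mathcal B(t_1)|\le C\e|x_0|^{-1}\jp{x_0/t_1}^{-3}$. Since
$\tau^{-2}d\tau=-|x_0|^{-1}d\sigma$ and $2\theta<1$, integration gives
\[
|g^0(t,x_0)|\le C\e t^{k\delta}|x_0|^{-1}\jp{x_0/t}^{-3}.
\]
This implies the second bound in \eqref{goal}, and Theorem \ref{A} is proved.

\section{Equations with null structure}\label{S5}
In this section we prove the sufficiency of \eqref{null} in Theorem \ref{B},
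and Corollary \ref{Cor}. Both follow from a statement which does not use
\eqref{sym}.
\begin{prop}\label{decay}
Let $v$ solve on $[1,T_*)$ a system of the form \eqref{eq} which satisfies
\eqref{null}. Suppose that \eqref{E} holds for $v$ when $j+|\alpha|\le N-3$,
and that $\n{Z^\alpha v}_\infty\la\e_1/t$ for $|\alpha|\le M$. Let
$\tilde v=v-e^{i(t-1)\Delta}v(1)$. Then for $|\alpha|\le M$ we have
\begin{equation}\label{sharp}
\n{Z^\alpha\tilde v}_\infty\le C\e^2t^{-1},\qquad
|Z^\alpha v|\le C\e t^{-1}\jp\nu^{-3}.
\end{equation}
If $T_*=\infty$, then $e^{-it\Delta}v(t)$ converges in $L^2$.
\end{prop}
With $v=u$, Propositions \ref{energy} and \ref{decay} improve \eqref{bsB}.
This gives global existence, \eqref{lin} and scattering under \eqref{null}. In
Corollary \ref{Cor}, the solution is global by Theorem \ref{A}, and
$v=\nabla u$ solves $Pv=\nabla(f(v,\nabla v))$. This system satisfies
\eqref{null}, and the hypotheses on $v$ follow from \eqref{E} and \eqref{R}.
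So the corollary follows too.

We begin the proof of Proposition \ref{decay} with the algebra. A \emph{wave
of order $k$} is a complex linear combination of components of $Z^\alpha v$
with $|\alpha|\le k$. We use the null form
\[
W(b,c)=b\nabla c-c\nabla b=\frac1{2it}(bJc-cJb),
\]
for which see \cite{IKS} and the references there.
\begin{lem}\label{alg}
If $a$ is a wave of order $k\le N-6$, then
\begin{equation}\label{str}
Pa=\dv(V_0+V_2+V_{-2})+\mathcal W+\mathcal C .
\end{equation}
Here $V_0$, $V_2$, $V_{-2}$ are linear combinations of $b\bar c$, $bc$,
$\overline{bc}$, respectively, and $\mathcal W$ is a linear combination of
components of $W(b,c)$ and their conjugates. The orders of the waves $b,c$ add
up to at most $k+3$. The term $\mathcal C$ is a cubic form in waves of order
$k+2$ and their conjugates, plus a remainder bounded by quartic monomials. In
each monomial at most one factor has order above $N/2+2$.
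\end{lem}
\begin{proof}
Write $Q=Q_2+Q_0+Q_{-2}$, where
$Q_m[e^{i\vartheta}v]=e^{im\vartheta}Q_m[v]$. By \eqref{null} with $\xi=0$,
each monomial of $Q_{\pm2}$ contains a derivative. So we can use
$2b\nabla c=\nabla(bc)+W(b,c)$ and its conjugate. Modulo a divergence, $Q_0$
equals $\sum\bar v_l\,c_{jl}(D)v_j$ with polynomials $c_{jl}$. By
\eqref{null}, $\sum c_{jl}(\xi)z_j\bar z_l=0$ for all $z$ and $\xi\neq0$, and
hence $c_{jl}=0$. The resulting form of $Q$ is preserved by $\partial_x$, $S$
and $\Omega$. The higher Taylor terms give $\mathcal C$.
\end{proof}

Let $\Pi_\mu$, $\mu\in2^{\mathbb Z}$, be Littlewood--Paley projections to
$\mu/2\le|\xi|\le2\mu$, and let $\Pi_\mu'=\Pi_{\mu/2}+\Pi_\mu+\Pi_{2\mu}$. By
\eqref{dc} and $[J,\Pi_\mu]=[x,\Pi_\mu]$, we have for $1\le p\le\infty$
\begin{equation}\label{JP}
\n{\Pi_\mu Jg}_p+\n{J\Pi_\mu g}_p\le\frac C\mu
\sum_{g'\in\{g,Sg,\Omega g,tPg\}}\|\Pi_\mu'g'\|_p .
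\end{equation}
We set $\tn g=\n g_2+\n{Jg}_2+t^{-2}\n g_{\Sigma^2}$.
\begin{lem}\label{Jlem}
Every wave $a$ of order $N-15$ satisfies
\[
\tn a+t\n a_\infty+\n{\hat a}_\infty\la\e .
\]
\end{lem}
\begin{proof}
Let $H(\sigma,k)$ be the assertion that
\[
\n{\Pi_\lambda a}_2+t\n{\Pi_\lambda Pa}_2\la\e\min(\lambda,1)^\sigma
\]
for all $\lambda$ and all waves $a$ of order $k$. We know $H(0,N-3)$. We show
that $H(\sigma,k+5)$ implies $H(\sigma+1/2,k)$ for $\sigma=0,1/2$. By
Duhamel's formula, it is enough to estimate $\Pi_\lambda Pa$ for
$\lambda\le1$.

We have $\n{V_m}_2+\n{\mathcal C}_1\la\e/t$. By Bernstein's inequality, these
terms of \eqref{str} contribute $\tilde O(\e\lambda/t)$. The same is true of
the part of $W(b,c)$ in which both factors have dyadic frequency at most
$8\lambda$. The rest consists of the terms
$W_\mu=W(\Pi_\mu b,\Pi_{\mu'}c)$ with $\mu/4\le\mu'\le4\mu$. We use either
expression for $W$, together with \eqref{JP}, and find
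\begin{align*}
\n{W_\mu}_1&\la\e^2\min(\mu,(t\mu)^{-1})\min(\mu,1)^{2\sigma},\\
\n{W_\mu}_2&\la\e t^{-1}\min(\mu,(t\mu)^{-1}).
\end{align*}
In the second line, the factor of lower order is placed in $L^\infty$. For
$\sigma=0$, summation gives
\[
\Big\|\Pi_\lambda\sum W_\mu\Big\|_2\la\e\min(\lambda t^{-1/2},t^{-3/2})
\le\e\lambda^{1/2}/t .
\]
For $\sigma=1/2$, we have $\sum\n{W_\mu}_1\la\e^2/t$, which gives
$\tilde O(\e\lambda/t)$.

Thus $H(1,N-13)$ holds. By \eqref{JP}, we obtain
$\n{\Pi_\mu Ja}_2\la\e\min(1,1/\mu)$. We also have
$\n{\Pi_\mu Ja}_2\le C\mu\n{Ja}_1\la\e\mu t^3$ by \eqref{E}. Summing in $\mu$,
we find $\n{Ja}_2\la\e$. The other bounds follow from \eqref{E} and Lemma
\ref{sob}.
\end{proof}

Consider a product of $k\le3$ functions $g_i$, some of them conjugated. Let
$m$ be the number of unconjugated factors minus the number of conjugated ones.
The operator $J^{(m)}$ acts on the product by the Leibniz rule, replacing
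$g_i$ by $Jg_i$ and $\bar g_i$ by $-\overline{Jg_i}$. As $\Sigma^2$ is an
algebra, Lemma \ref{sob} gives
\begin{equation}\label{prod}
\n{\F[\text{product}]}_\infty\la t^{1-k}\prod\tn{g_i}\qquad\text{if }m\ne0 .
\end{equation}
For $k=3$ the condition $m\ne0$ always holds. Quartic terms can be estimated
in $L^1$. Hence, for a wave $a$ of order $N-20$ and any $g$, we have
\begin{equation}\label{cub}
\|\hat{\mathcal C}\|_\infty\la\e^3t^{-2},\qquad
\n{\F[g\,Pa]}_\infty\la\e^2t^{-2}\tn g .
\end{equation}
\begin{lem}\label{Wlem}
For waves $b,c$ of order $N-20$, we have
\[
\n{\F W(b,c)}_\infty\la\e^2t^{-5/4}.
\]
\end{lem}
\begin{proof}
It suffices to show that $\n{\F[bJc]}_\infty\la\e^2t^{-1/4}$. We split $Jc$
smoothly at frequency $\mu=t^{-1/4}$. The low frequencies contribute at most
$C\mu\|\hat b\|_\infty\n{Jc}_2\la\e^2\mu$. By \eqref{dc}, the high frequency
part is a sum of terms $m(D)g$, where $g\in\{c,Sc,\Omega c,tPc\}$ and
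$\n m_{C^2}\le C\mu^{-3}$. For fixed $\xi$ we have
\[
\F[b\,m(D)g](\xi)=\F[g\,m(\xi-D)b](\xi),\qquad\tn{m(\xi-D)b}\la\e\mu^{-3}.
\]
By \eqref{prod} and \eqref{cub}, these terms are $\tilde O(\e^2\mu^{-3}/t)$.
\end{proof}

We can now remove the loss $t^{C\delta}$ from the bound for the profile
$f_a(t,\xi)=e^{it|\xi|^2}\hat a(t,\xi)$.
\begin{lem}\label{prof}
Let $a$ be a wave of order $N-30$. For $1\le t'\le t\le2t'$, we have
\begin{equation}\label{incr}
|f_a(t,\xi)-f_a(t',\xi)|\la\e^2\jp\xi^{-2}\p{t^{-1/8}+\jp{t\xi}^{-1/2}}.
\end{equation}
Moreover $|f_a(t,\xi)-f_a(1,\xi)|\le C\e^2$ for all $t$ and $\xi$.
\end{lem}
\begin{proof}
We insert \eqref{str} in $i\partial_tf_a=e^{it|\xi|^2}\F Pa$, at first for
waves of order $N-24$. By Lemma \ref{Wlem} and \eqref{cub}, the terms
$\mathcal W$ and $\mathcal C$ contribute $\tilde O(\e^2t^{-1/4})$ to the
increment.

For $V_{\pm2}$ we use a normal form argument in the sense of Shatah \cite{Sh}.
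We have
\[
(i\partial_t+\tfrac12\Delta)(bc)=bPc+cPb
-\tfrac12\big(W_j(b,\partial_jc)+W_j(c,\partial_jb)\big).
\]
So for $m=\pm2$, \eqref{prod}, \eqref{cub} and Lemma \ref{Wlem} give
\[
\hat V_m=\tilde O(\e^2/t),\qquad
(i\partial_t-|\xi|^2/m)\hat V_m=\tilde O(\e^2t^{-5/4}).
\]
Since $m\ne1$, we may either integrate directly or integrate by parts in time.
We obtain
\[
\Big|\int_{t'}^te^{i\tau|\xi|^2}\xi\cdot\hat V_m\,d\tau\Big|
\la\e^2\min(|\xi|,|\xi|^{-1}t^{-1/4})\le\e^2t^{-1/8}.
\]

For $V_0$ we use angular regularity. Van der Corput's lemma on circles gives
\[
|\hat g(\xi)|\le C\int(|x||\xi|)^{-1/2}(|g|+|\Omega g|)\,dx .
\]
We apply this to $g=2it\nabla(b\bar c)=\bar cJb-b\overline{Jc}$. Every wave
$c$ of order $N-15$ satisfies
$\||x|^{-1/2}c\|_2^2\le Ct\n c_\infty^2+t^{-1}\n c_2^2\la\e^2/t$. Together
with $\n{b\bar c}_1\la\e^2$, this yields
\begin{equation}\label{V0}
|\F[b\bar c](t,\xi)|\la\e^2\jp{t\xi}^{-3/2}.
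\end{equation}
So $V_0$ contributes $\tilde O(\e^2\jp{t\xi}^{-1/2})$. Applying these bounds
to $(1-\Delta)a$, we obtain \eqref{incr} for waves of order $N-26$. For such
waves, summation over dyadic intervals gives
\begin{equation}\label{L2}
\n{f_a(t)-f_a(t')}_2\le C\e^2(t')^{-1/9},\qquad\n{f_a(t)}_2\le C\e
\qquad(1\le t'\le t).
\end{equation}

In the last assertion, only the contribution of $V_0$ remains to be summed. We
claim that
\begin{equation}\label{V0'}
|\F[b\bar c](t,\xi)|\le C\e^2\jp z^{-4/3},\qquad z=t\xi,
\end{equation}
with no loss in $t$. This gives $\int_1^t|\xi||\hat V_0|\,d\tau\le C\e^2$, as
required. Let $t'=\jp z^{12}$. If $t\le t'$, then \eqref{V0'} follows from
\eqref{V0}. If $t>t'$, we use
\[
|\F[b\bar c](t,z/t)|=\frac1{4\pi^2}\Big|\int e^{-2iz\cdot\eta}
f_b(t,\eta+z/t)\overline{f_c(t,\eta)}\,d\eta\Big|
\]
and replace $t$ by $t'$, keeping $z$ fixed. By \eqref{L2} and
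$\n{\nabla f_b(t')}_2=2\pi\n{Jb(t')}_2$, the error is at most
\[
C\e^2\big((t')^{-1/9}+|z|(t')^{-1+C\delta}\big)\le C\e^2\jp z^{-4/3}.
\]
At time $t'$ the claim is already known.
\end{proof}

The scattering statement in Proposition \ref{decay} follows from \eqref{L2}.
We now prove \eqref{sharp}. Let $a$ be a component of $Z^\alpha v$ with
$|\alpha|\le N-40$, and let $\tilde a$ be the corresponding component of
$Z^\alpha\tilde v$. Then $P\tilde a=Pa$ and
$\n{\tilde a(1)}_{\Sigma^2}\le C\e^2$. For $t\le2$, Duhamel's formula gives
$\n{\tilde a}_\infty\le C\e^2$. So we fix $t\ge2$.

By Lemma \ref{prof}, the profiles of $S^i\Omega^j\tilde a$ with $i+j\le4$ are
bounded by $C\e^2$. We also have
\[
f_{Sg}=(2t\partial_t-\xi\cdot\nabla_\xi-2)f_g,\qquad f_{\Omega g}=\Omega f_g .
\]
Take $\chi\in C_0^\infty((1/2,1))$ with $\int\chi=1$, and set
\[
m(\xi)=\int f_{\tilde a}(\sigma t,\xi)\chi(\sigma)\,d\sigma,\qquad
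a^*=\F^{-1}[e^{-it|\xi|^2}m].
\]
Integration by parts in $\sigma$ shows that
$(\xi\cdot\nabla)^i\Omega^jm$ is bounded by $C\e^2$ for $i+j\le4$. Hence
\[
|\partial^\beta m(\xi)|\le C\e^2|\xi|^{-|\beta|}\qquad(|\beta|\le4).
\]
The bounds for $|\beta|\le3$ imply $\n{a^*}_\infty\le C\e^2/t$. Indeed, after
the change of variable $\zeta=t^{1/2}\xi$, a smooth piece near $\zeta=0$ is
estimated trivially. For the rest, three integrations by parts give
$|\int e^{-i|\zeta-\zeta_0|^2}g\,d\zeta|\le C\n g_{C^3}$, uniformly in
$\zeta_0$.

The same argument gives $\n{J\Pi_\lambda a^*}_\infty\le C\e^2/(\lambda t)$,
while $\n{J\Pi_\lambda a^*}_2\le C\e^2$. So the estimate
\begin{equation}\label{L4}
\n{J\Pi_\lambda g}_4\la\e^2(\lambda t)^{-1/2}
\end{equation}
holds for $g=a^*$. We check it for $g=\tilde a$, using the
Gagliardo--Nirenberg inequalities for $e^{-i\psi}g$:
\begin{equation}\label{GN}
\n g_4^2\le Ct^{-1}\n g_2\n{Jg}_2,\qquad
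\n g_\infty^3\le Ct^{-2}\n g_2\n{Jg}_4^2 .
\end{equation}
Let $g\in\{\tilde a,S\tilde a,\Omega\tilde a\}$. We have
$\n{\Pi_\lambda g}_2\le C\e^2\lambda$, and the same for $Sg$ and $\Omega g$.
By \eqref{str}, \eqref{cub} and Lemmas \ref{Jlem} and \ref{Wlem}, we have
$t\n{\Pi_\lambda Pg}_2\la\e^2\lambda$ and $t\n{Pg}_\infty\la\e^2/t$. So
\eqref{JP} gives $\n{J\Pi_\lambda g}_2\la\e^2$, and
\[
\n{\Pi_\lambda g}_4+t\n{\Pi_\lambda Pg}_4\la\e^2(\lambda/t)^{1/2}.
\]
Now \eqref{JP} with $p=4$ gives \eqref{L4} for $\tilde a$.

By \eqref{incr}, the remainder $a'=\tilde a(t)-a^*$ satisfies
\[
|\F a'|\la\e^2\jp\xi^{-2}\p{t^{-1/8}+\jp{t\xi}^{-1/2}}.
\]
The frequencies $\lambda<t^{-3/4}$ therefore contribute
$\tilde O(\e^2t^{-3/2})$ to $\n{a'}_\infty$. For $\lambda\ge t^{-3/4}$,
\eqref{L4} and \eqref{GN} give
\[
\n{\Pi_\lambda a'}_\infty\la\e^2\big(t^{-2}\cdot\lambda\jp\lambda^{-2}t^{-1/8}
\cdot(\lambda t)^{-1}\big)^{1/3}=\e^2\jp\lambda^{-2/3}t^{-25/24}.
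\]
We sum in $\lambda$ and obtain $\n{\tilde a}_\infty\le C\e^2/t$. By the
dispersive estimate for the free solution $a-\tilde a$, we also have
$\n a_\infty\le C\e/t$.

It remains to gain the weight, for $|\alpha|\le M$. By \eqref{JP} and Lemma
\ref{Jlem}, we have $\n{\Pi_\mu Ja}_\infty\la\e\min(\mu,(t\mu)^{-1})$, and so
$\n{Ja}_\infty\la\e t^{-1/2}$. The same holds for the first two derivatives of
$a$. Using $x=J-2it\nabla$ three times, we find
\[
\jp\nu^3|a|\le C\e t^{-1}+\tilde O(\e\jp\nu^2t^{-3/2}).
\]
This suffices for $\nu\le t^{1/5}$. For $\nu\ge t^{1/5}$ we use
$\jp\nu^9|a|\la\e$, which follows from \eqref{E} and Sobolev's inequality.
This completes the proof of Proposition \ref{decay}.

\section{Necessity of the null condition}\label{S6}
In this last section we derive \eqref{null} from \eqref{lin}. The datum is
again placed at $t=0$. Let $\varphi$ be a Schwartz function, let
$u_1=e^{it\Delta}\varphi$, and let $u^\e$ be the solution with datum
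$\e\varphi$. By Proposition \ref{local}, $u^\e=O(\e)$ in $\Sigma^s$ on each
bounded interval as $\e\to0$. Duhamel's formula then gives, in $L^2$ for fixed
$t$,
\[
\frac{u^\e-\e u_1}{\e^2}\to\sum_{m=0,\pm2}I_m,\qquad
I_m(t)=-i\int_0^te^{i(t-\tau)\Delta}Q_m[u_1(\tau)]\,d\tau .
\]
We use \eqref{lin} for the data $e^{i\vartheta}\e\varphi$ with
$\vartheta=0,\pi/3,2\pi/3$. This separates the three terms and gives
$t\n{I_m(t)}_\infty\le C$ for each $m$. Consequently, for
$\chi\in C_0^\infty(\R^2\setminus0)$,
\begin{equation}\label{nec}
\int\hat I_m(t,t^{-1/2}\zeta)\chi(\zeta)\,d\zeta
=\int I_m(t,x)\hat\chi(t^{-1/2}x)\,dx=O(1)\qquad(t\to\infty).
\end{equation}

For $m=0$ we have
\[
e^{i\tau|\xi|^2}\F Q_0[u_1(\tau)](\xi)
=\int e^{-2i\tau\xi\cdot\eta}b(\xi,\eta)\,d\eta=\hat b(\xi,2\tau\xi).
\]
Here $b$ is a Schwartz function, $\hat b$ is its Fourier transform in $\eta$,
and $b(0,\eta)=(2\pi)^{-2}Q_0[\hat\varphi(\eta)e^{ix\cdot\eta}]$. Hence,
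locally uniformly in $\zeta\ne0$,
\[
t^{-1/2}\hat I_0(t,t^{-1/2}\zeta)\to\frac{e^{-i|\zeta|^2}}{2i|\zeta|}
\int_0^\infty\hat b(0,\sigma\zeta/|\zeta|)\,d\sigma .
\]
By \eqref{nec}, this limit vanishes. Integrating over the directions, we find
\[
0=\int\hat b(0,z)\frac{dz}{|z|}=2\pi\int b(0,\eta)\frac{d\eta}{|\eta|}.
\]
We take $\hat\varphi=a\phi$ with $a\in\C^d$ and an arbitrary
$\phi\in C_0^\infty$, and conclude that $Q_0[ae^{ix\cdot\eta}]=0$ for all $a$
and $\eta$.

For $m=\pm2$, we apply the stationary phase formula to the convolution which
defines $\F Q_m[u_1]$. For $\tau\ge1$ and $|\xi|\le1$, it gives
\[
\F Q_m[u_1(\tau)](\xi)=\frac{c_m}\tau e^{-i\tau|\xi|^2/m}
\p{Q_m(\hat\varphi(0),0,0)+O(|\xi|+\tau^{-1})}
\]
with $c_m\ne0$. Hence, locally uniformly in $\zeta$,
\[
\hat I_m(t,t^{-1/2}\zeta)=-ic_me^{-i|\zeta|^2}Q_m(\hat\varphi(0),0,0)\log t
+O(1).
\]
By \eqref{nec}, $Q_{\pm2}(a,0,0)=0$ for all $a$. For $\xi\ne0$, the functions
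$Q_{\pm2}[ae^{ix\cdot\xi}]$ always have mean value zero. Thus \eqref{null}
holds, and Theorem \ref{B} is proved.

\end{document}
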